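\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{{\mathbf E}}
\renewcommand{\P}{{\mathbf P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
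\newcommand{\cZ}{\mathcal Z}
\newcommand{\fF}{\mathfrak F}
\newcommand{\bu}{\mathbf u}
\newcommand{\bp}{\mathbf p}
\newcommand{\br}{\mathbf r}
\newcommand{\bz}{\mathbf z}

\title[The nonlinear spectral radius of a large random matrix]{The nonlinear spectral radius of a large random matrix\\ and global stability of random networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a real $n\times n$ matrix with i.i.d.\ centred entries of variance $1/n$ and finite fourth moment. Its spectral radius is close to one and its norm is close to two. We prove that the smaller number also governs nonlinear dynamics, uniformly in the initial condition. For every $g<1$, with probability tending to one, all solutions of $\dot u=-u+gX\phi(u)$ decay exponentially, at any rate below $1-g$, simultaneously for all $1$-Lipschitz functions $\phi$ with $\phi(0)=0$. Thus $g=1$ is the exact threshold for global stability in the model of Sompolinsky, Crisanti and Sommers. We also prove the echo state property of driven random networks up to the same threshold. The main tool is an extension of Gordon's Gaussian min--max inequality from vector to matrix variables.
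\end{abstract}

\maketitle

\section{Introduction}

An $n\times n$ matrix $X$ with independent, identically distributed (i.i.d.) entries is the basic model for the couplings in a large system whose details are unknown. We normalize the entries to have mean zero and variance $1/n$. In 1972 May \cite{May} asked for which coupling strengths $g$ the system $\dot u=-u+gXu$ is stable. This equation arises by linearizing a nonlinear system at an equilibrium. The best known example is the network of Sompolinsky, Crisanti and Sommers \cite{SCS},
\begin{equation}\label{scs}
\frac{\dd}{\dd t}u(t)=-u(t)+gX\phi(u(t)),\qquad u(t)\in\R^n,
\end{equation}
where $\phi=\tanh$ acts on each coordinate. In 1988 they predicted from a mean field calculation that the network comes to rest if $g<1$ and is chaotic if $g>1$.

The linear problem is by now very well understood. Geman \cite{Geman} proved that the spectral radius satisfies $\rho(X)\le 1+o(1)$. Bai and Yin \cite{BY} obtained this under a fourth moment condition from the bound
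\begin{equation}\label{baiyin}
\|X^k\|_{\op}\le k+1+o(1)\qquad\text{for each fixed }k.
\end{equation}
The circular law \cite{TV} gives the matching lower bound, and Bordenave, Chafa\"i and Garc\'ia-Zelada \cite{BCG} showed that two moments suffice. After the nearly optimal rate of convergence was found in \cite{AEK}, three-term asymptotics were obtained for complex entries by Cipolloni, Erd\H os, Schr\"oder and Xu \cite{CESX} for the rightmost eigenvalue and by Cipolloni, Erd\H os and Xu \cite{CEX1} for $\rho(X)$. The Gumbel law followed in \cite{CEX2}. See \cite{Han} for large deviations and \cite{EKR} for the linear dynamics at $g=1$.

These results describe \eqref{scs} only near the origin. They leave open whether the network recovers from a large perturbation, or whether other equilibria, cycles or chaotic sets exist already for some $g<1$. No general principle excludes this. Kalman \cite{Kalman} conjectured that a system with one scalar nonlinearity is globally stable if all the linear systems with the same slopes are stable, but this is false from dimension four on \cite{Barabanov}. The same difficulty is familiar in reservoir computing \cite{Jaeger}. There a random recurrent network is scaled to have spectral radius below one, in the expectation that it will then forget its initial state. This \emph{echo state property} can fail for particular matrices \cite{YJK}, and the standard sufficient condition loses a factor two for random ones \cite{ZMW}.

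To our knowledge, the available results on \eqref{scs} are of three kinds. First, since $\|X\|_{\op}\to2$, the flow is a contraction for $g<1/2$. For increasing $\phi$ the Lyapunov function $\sum_i\int_0^{u_i}\phi$ gives global stability for $g<1/\sqrt2$ (see \cite{FT}), because the top eigenvalue of $(X+X^T)/2$ tends to $\sqrt2$. Second, dynamical mean field theory has been made rigorous for models of this type \cite{BG,MS,CT}. It describes bounded times and initial conditions independent of $X$, so it cannot detect an attractor with a small basin. Third, the Kac--Rice formula has been used to count equilibria in this and related models \cite{WT,FK,BFK}. Such counts do not see time dependent invariant sets.

We prove global stability in the whole range $g<1$. For every $\alpha<1-g$ there is a constant $C$ such that
\begin{equation}\label{informal}
\lim_{n\to\infty}\P\Big(|u(t)|\le Ce^{-\alpha t}|u(0)|\ \text{ for all }t\ge0,\ \text{all }u(0)\in\R^n\text{ and all }\phi\Big)=1,
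\end{equation}
where $\phi$ ranges over all $1$-Lipschitz functions with $\phi(0)=0$. Both the initial condition and the nonlinearity may be chosen after seeing $X$. The threshold and the rate are optimal. Behind \eqref{informal} is a nonlinear version of \eqref{baiyin}: the growth remains polynomial in $k$ when arbitrary deterministic $1$-Lipschitz maps of $\R^n$ that fix the origin are inserted between the factors of $X^k$.

\medskip

We now describe the new ideas. Traces, determinants and resolvents are not available for a nonlinear map. A union bound over initial conditions also fails: a net has $e^{Cn}$ points with $C$ large, while even for the linear system a given trajectory can fail to decay with probability $e^{-cn}$, where $c$ is small for $g$ near one.

We treat a whole trajectory as one unknown. Write $k$ time steps as the columns of an $n\times k$ matrix and insert exponential weights in time, as in the small gain method of control theory \cite{Zames}. The dynamics becomes
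\begin{equation}\label{static}
y=Xx,\qquad x=\Psi(y+r),\qquad x,y\in\R^{n\times k},
\end{equation}
where $\Psi$ is $\theta$-Lipschitz with $\theta<1$ and the rank one matrix $r$ carries the initial condition. For Gaussian $X$ we compare \eqref{static} with a problem involving only two independent Gaussian $n\times k$ matrices $H,H'$. Roughly speaking, a set of pairs $(x,y)$ can contain a solution of $y=Xx$ only if it contains a pair with
\begin{equation}\label{heur}
s:=\big\|y-H(x^Tx)^{1/2}\big\|_*\le-\langle H',x\rangle+o(1).
\end{equation}
Here $\|\cdot\|_*$ is the nuclear norm. The number $s$ measures how far $y$ is from what $Xx$ would be if $x$ were independent of $X$. Since $x=\Psi(y+r)$, the Sudakov--Fernique inequality bounds the right side of \eqref{heur} by $\theta(s+\|r\|_*)+o(1)$. Hence $s\le\|r\|_*/(1-\theta)+o(1)$, \emph{however long the trajectory is}. So $X$ acts on every trajectory as an isometry, up to an additive error controlled by the initial condition.

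For $k=1$ the comparison is Gordon's min--max inequality \cite{Gordon}, a standard tool of high dimensional statistics \cite{TOH}. Its restriction to vector variables is a known obstacle there, see e.g.\ \cite{AMS}. For $k\ge2$ the covariance difference in Gordon's proof has no sign, because the overlap matrix $x^Tx'$ of two configurations need not be symmetric. We observe that this is the only obstruction, and that symmetry is needed only for the outer variable of the min--max problem. In vector spin glasses, Panchenko \cite{Pan18} discovered that a small perturbation makes overlaps asymptotically symmetric. He derived this from ultrametricity and synchronization, and Mourrat \cite{Mourrat} used synchronization to obtain one-sided bounds in nonconvex models. We give a short direct proof of the symmetry from two identities of Ghirlanda--Guerra type \cite{GG} and Heron's formula.

Finally we pass to general entries. A trajectory that depends on $X$ can concentrate on a few coordinates, and there no invariance principle holds. We therefore keep $o(n)$ rows and columns of $X$, replace only the remaining block by a Gaussian one, and use the contraction once more to control the rows that were kept.

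\subsection*{Notations and conventions}
The Euclidean norm of a vector is $|\cdot|$. For matrices, $\langle x,y\rangle=\Tr x^Ty$, and $\|\cdot\|$, $\|\cdot\|_{\op}$, $\|\cdot\|_*$ are the Frobenius, operator and nuclear norms. Balls, nets and Lipschitz constants refer to $|\cdot|$ or $\|\cdot\|$. For $v\in\R^{n\times k}$ with $n\ge k$ we have
\[
\|v\|\le\|v\|_*=\max\{\langle U,v\rangle:U^TU=1\}\le\sqrt k\,\|v\|.
\]
We write $x_i$ for the $i$-th row of $x$, $x_S$ for the rows in a set $S$, and $X_{IS}$ for a block of $X$.

If $\cH$ is a real Hilbert space, an element $\mathbf v\in\cH^n$ is viewed as a matrix with $n$ rows in $\cH$, that is, as an operator $\cH\to\R^n$. The matrix $X$ acts on the row index, and an operator $\cK$ on $\cH$ acts on each row. Then $\|X\mathbf v\|_*\le\|X\|_{\op}\|\mathbf v\|_*$ and $\|\cK\mathbf v\|_*\le\|\cK\|_{\HS}\|\mathbf v\|$, where HS stands for Hilbert--Schmidt.

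The letters $W,H,H'$ always denote independent matrices with i.i.d.\ $N(0,1/n)$ entries. ``With high probability'' means with probability tending to one. Constants $c,C>0$ do not depend on $n$ and may change between occurrences, and $n$ is large compared with all fixed parameters.

\section{Statement of the main results}

\begin{assumption}\label{ass}
The entries of $X$ are $X_{ij}=n^{-1/2}\chi_{ij}$, where the $\chi_{ij}$ are independent copies of a fixed real random variable $\chi$ with $\E\chi=0$, $\E\chi^2=1$ and $\E\chi^4<\infty$.
\end{assumption}

The nonlinearity need not act coordinatewise.

\begin{definition}\label{def:small}
Let $\fF=\fF_n$ be a deterministic family of $1$-Lipschitz maps $\Phi:\R^n\to\R^n$ with $\Phi(0)=0$. We call $\fF$ \emph{small} if, for all fixed $R,\epsilon>0$, it contains an $\epsilon$-net of cardinality $e^{o(n)}$ for the uniform distance on $\{|u|\le R\}$. We call it \emph{scale invariant} if $s^{-1}\Phi(s\,\cdot)\in\fF$ for all $\Phi\in\fF$ and $s>0$.
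\end{definition}

Any single map forms a small family. The main example is the family $\mathfrak L$ of \emph{all} maps $u\mapsto(\phi(u_i))_{i\le n}$ with $\phi:\R\to\R$ $1$-Lipschitz and $\phi(0)=0$. It is scale invariant. To see that it is small, record $\phi(s)/s$ to precision $\epsilon$ at the $O(\log n)$ points $s=\pm\epsilon n^{-1/2}(1+\epsilon)^j$, $j\ge0$, that lie in $[-R,R]$. There are $n^{O(1)}$ possible records. Two functions with the same record differ by at most $2\epsilon n^{-1/2}+3\epsilon|s|$ on $[-R,R]$, so the corresponding maps differ by at most $(2+3R)\epsilon$ on the ball. The same argument covers the maps $u\mapsto A\phi(Bu)$ for given deterministic $n\times n$ matrices $A,B$ of operator norm at most one.

\begin{theorem}[Global stability]\label{thm:main}
Let $X$ satisfy Assumption~\ref{ass} and let $\fF$ be small and scale invariant, for example $\fF=\mathfrak L$. Fix $0<g<1$ and $0<\alpha<1-g$. There is $C=C(g,\alpha)$ such that, with high probability, for every $\Phi\in\fF$, every solution of $\dot u=-u+gX\Phi(u)$ satisfies
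\[
|u(t)|\le Ce^{-\alpha t}|u(0)|\qquad\text{for all }t\ge0.
\]
\end{theorem}

By the circular law, no $\alpha>1-g$ is possible even for $\Phi(u)=u$.

\begin{corollary}[The threshold]\label{cor}
Consider \eqref{scs} with $\phi=\tanh$ under Assumption~\ref{ass}. If $0<g<1$, then with high probability every solution tends to zero. If $g>1$, then with high probability the initial conditions whose solutions tend to zero form a Lebesgue null set.
\end{corollary}

In discrete time we define, in analogy with Gelfand's formula,
\[
N_k(\fF):=\sup_{\Phi_1,\dots,\Phi_k\in\fF}\ \sup_{|u|\le1}\big|(X\Phi_k)\circ\cdots\circ(X\Phi_1)(u)\big|,
\qquad \rho_{\fF}(X):=\inf_{k\ge1}N_k(\fF)^{1/k}.
\]
For scale invariant $\fF$ the sequence $N_k$ is submultiplicative, so the infimum is also the limit. We call $\rho_\fF(X)$ the \emph{nonlinear spectral radius}. If $\fF$ contains the identity, then $\rho(X)\le\rho_\fF(X)\le\|X\|_{\op}$.

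\begin{theorem}[Nonlinear spectral radius]\label{thm:radius}
Let $X$ satisfy Assumption~\ref{ass} and let $\fF$ be small. For every fixed $k$, with high probability,
\[
N_k(\fF)\le17(k+1)^2.
\]
In particular $\rho_{\mathfrak L}(X)\to1$ in probability.
\end{theorem}

Some restriction on the size of $\fF$ is necessary. For the family of all orthogonal matrices, the polar decomposition gives $\rho_\fF(X)=\|X\|_{\op}\to2$.

Next we consider networks driven by an input,
\begin{equation}\label{driven}
\dot u=-u+gX\phi(u)+b(t)\qquad\text{or}\qquad u(t+1)=gX\phi(u(t))+b(t).
\end{equation}
Fix $b_0>0$ and a deterministic subspace $\mathcal I\subset\R^n$ of dimension $o(n)$. An input is \emph{admissible} if it is measurable, takes values in $\mathcal I$, and satisfies $|b(t)|\le b_0\sqrt n$.

\begin{theorem}[Echo state property]\label{thm:echo}
Let $X$ satisfy Assumption~\ref{ass}. Let $\phi:\R\to\R$ be bounded, with $|\phi'|\le1$ and $\phi'$ Lipschitz. Fix $0<g<1$ and $R_0>0$. Fix $0<\alpha<1-g$ in continuous time, or $0<\alpha<\log(1/g)$ in discrete time. There is a constant $C$ such that, with high probability, for every admissible input, any two solutions of \eqref{driven} with $|u(0)|,|u'(0)|\le R_0\sqrt n$ satisfy
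\[
|u(t)-u'(t)|\le Ce^{-\alpha t}|u(0)-u'(0)|\qquad\text{for all }t\ge0.
\]
Moreover, for every constant admissible input there is a unique equilibrium, and it attracts all solutions.
\end{theorem}

These results rest on the following comparison inequality. For $k=1$ it holds without error and is due to Gordon \cite{Gordon}.

\begin{theorem}[Min--max inequality for matrix variables]\label{thm:gordon}
For all $k\in\N$ and $L>0$ there is a sequence $\epsilon_n\to0$ with the following property. Let $P,Q$ be positive semidefinite $k\times k$ matrices of trace at most $L$. Let $(x_\sigma)_{\sigma\in\Sigma}$ be at most $e^{Ln}$ matrices in $\R^{n_2\times k}$ with $x_\sigma^Tx_\sigma=Q$. Let $\cU\subset\{U\in\R^{n_1\times k}:U^TU=P\}$ be compact and let $f:\Sigma\times\cU\to\R$ be continuous. Then, for $W,H,H'$ of sizes $n_1\times n_2$, $n_1\times k$, $n_2\times k$,
\begin{multline}\label{gordon}
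\E\min_{\sigma\in\Sigma}\max_{U\in\cU}\Big[\langle U,Wx_\sigma\rangle+f(\sigma,U)\Big]\\
\ge\E\min_{\sigma\in\Sigma}\max_{U\in\cU}\Big[\langle U,HQ^{1/2}\rangle+\langle H'P^{1/2},x_\sigma\rangle+f(\sigma,U)\Big]-\epsilon_n .
\end{multline}
\end{theorem}

\begin{remark}
We locate the threshold for global stability at $1+o(1)$. We do not determine it on the much finer scale on which the linear threshold is known \cite{CESX,CEX1,CEX2}. We also do not prove that the motion is chaotic for $g>1$.
\end{remark}

\section{Summary of the methods of the proof}\label{sec:summary}

\subsection{Standard tools}
We use two facts about Gaussian processes, see \cite{Ver}. First, if $F$ is an $\ell$-Lipschitz function of a standard Gaussian vector, then $\P(|F-\E F|>t)\le2e^{-t^2/2\ell^2}$. Second, define the \emph{width} of a nonempty bounded set of matrices by
\[
w(\cZ):=\E\sup_{z\in\cZ}\langle H,z\rangle .
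\]
By the Sudakov--Fernique inequality, $w(\Psi(\cZ))\le\theta w(\cZ)$ for every $\theta$-Lipschitz map $\Psi$. If $H$ has at most $n$ rows and $k$ columns, then $\E\|H\|_{\op}\le1+\sqrt{k/n}$. Hence, for every fixed matrix $G$,
\begin{equation}\label{SF}
\E\sup_{\|V\|_*\le s}\langle H,\Psi(G+V)\rangle\le\theta s\big(1+\sqrt{k/n}\big).
\end{equation}

\begin{lemma}\label{lem:norm}
Under Assumption~\ref{ass} the following hold.
\begin{enumerate}
\item[(i)] $\|X\|_{\op}\le3$ with high probability. If $\chi$ is bounded, this fails with probability at most $e^{-cn}$.
\item[(ii)] For every $\epsilon>0$ there is a matrix $\widehat X$ that satisfies Assumption~\ref{ass} with a bounded variable $\widehat\chi$, such that $\|X-\widehat X\|_{\op}\le\epsilon$ with high probability.
\item[(iii)] There is a function $\omega$, depending only on the law of $\chi$, with $\omega(\delta)\to0$ as $\delta\to0$, such that for fixed $\delta$, with high probability, all submatrices of $X$ with at most $\delta n$ rows and at most $\delta n$ columns have operator norm at most $\omega(\delta)$.
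\end{enumerate}
\end{lemma}

\begin{proof}
For centred $\chi$ with finite fourth moment, $\|X\|_{\op}\to2(\E\chi^2)^{1/2}$ by \cite{YBK}. With Talagrand's concentration inequality for convex Lipschitz functions this gives (i). For (ii), let $\widehat\chi$ be the centred and normalized version of $\chi\mathbf 1_{|\chi|\le M}$ with $M$ large, and apply \cite{YBK} to $\chi-\widehat\chi$. For bounded entries, \cite[Theorem 4.4.5]{Ver} and a union bound give (iii) with $C\sqrt{\delta\log(e/\delta)}$. The general case then follows from (ii).
\end{proof}

\subsection{Proof strategy}
All the dynamical results follow from the next proposition. It says that $X$ expands trajectories by no more than an additive error. The term $\bz$ and the operator $B$ are needed only for Theorem~\ref{thm:echo}; on a first reading one may take $\bz=0$ and $B=1$.

\begin{proposition}\label{prop:key}
Let $X$ satisfy Assumption~\ref{ass}. Fix a real Hilbert space $\cH$, a finite dimensional subspace $\cE\subset\cH$, a Hilbert--Schmidt operator $\cK$ on $\cH$, and numbers $\lambda\ge1$, $\theta<1$ with $\lambda\|\cK\|_{\op}\le\theta$. Fix $R,\epsilon>0$ and $\delta\in(0,1)$. Then there is $\epsilon'>0$ such that for every deterministic set $\mathfrak G$ of $e^{o(n)}$ $\lambda$-Lipschitz maps $\cH^n\to\cH^n$ the following holds with high probability.

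Suppose that $F\in\mathfrak G$ and
\begin{equation}\label{loop}
\bu=\br+X\cK\bp,\qquad\|\bp-F(\bu)-\bz\|\le\epsilon',
\end{equation}
where $\br\in\cE^n$, $\bz$ has at most $\delta n$ nonzero rows, and $\|\br\|_*,\|\bp\|,\|\bz\|\le R$. Then for every operator $B$ on $\cH$ with $\|B\|_{\op}\le1$,
\begin{equation}\label{key}
\|B\bu\|\le\|B\cK\bp\|+\frac{5\|\br\|_*}{1-\theta}+\Big(\frac{6\|\cK\|_{\HS}\,\delta^{1/4}}{1-\theta}+\omega(\delta)\Big)\|\bz\|+\epsilon .
\end{equation}
\end{proposition}

Two features matter. The coefficient of $\|B\cK\bp\|$ is $1$ rather than $\|X\|_{\op}$, and the coefficient of $\|\br\|_*$ does not depend on $\cH$. The proof has three steps.
\begin{enumerate}
\item[Step 1.] For Gaussian entries we show that every solution $y$ of \eqref{static} is close to a typical Gaussian matrix (Section~\ref{sec:step1}). This uses Theorem~\ref{thm:gordon}, which is proved independently in Section~\ref{sec:gordon}.
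\item[Step 2.] We prove a finite dimensional version of \eqref{key} for bounded entries, with exponentially small failure probability (Section~\ref{sec:step2}).
\item[Step 3.] We approximate $\cK$ by an operator of finite rank and $X$ by a matrix with bounded entries (Section~\ref{sec:step3}).
\end{enumerate}
We first deduce Theorems~\ref{thm:main} and~\ref{thm:radius}. Theorem~\ref{thm:echo} is deduced in Appendix~\ref{app:echo}. In these proofs we work on the event $\|X\|_{\op}\le3$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\alpha'\in(\alpha,1-g)$ and $T>0$. Let $\cH=L^2[0,T]$ and
\begin{equation}\label{K}
(\cK f)(t):=g\int_0^te^{-(1-\alpha')(t-s)}f(s)\,\dd s .
\end{equation}
This operator is Hilbert--Schmidt, and $\|\cK\|_{\op}\le\theta:=g/(1-\alpha')<1$ by Young's inequality. Let $u$ be a solution with $|u(0)|=1$; then $|u(t)|\le e^{4t}$. Set
\[
\bu(t)=e^{\alpha't}u(t),\qquad\bp(t)=e^{\alpha't}\Phi(u(t)),\qquad\br(t)=e^{-(1-\alpha')t}u(0).
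\]
Duhamel's formula reads $\bu=\br+X\cK\bp$. We have $\|\bp\|\le\|\bu\|$. The rows of $\br$ lie in a fixed one dimensional space, and $\|\br\|_*=\|\br\|\le(2g)^{-1/2}$.

Let $\mathfrak G$ consist of the $1$-Lipschitz maps $F(\mathbf f)(t)=e^{\alpha't}\widetilde\Phi(e^{-\alpha't}\mathbf f(t))$, where $\widetilde\Phi$ runs through a sufficiently fine net of $\fF$ on the ball of radius $e^{4T}$. Then \eqref{loop} holds with $\bz=0$ for some $F\in\mathfrak G$. Proposition~\ref{prop:key} with $B=1$ and $\epsilon=1$ shows that, with high probability, for all $\Phi$ and all such solutions,
\[
(1-\theta)\|\bu\|\le\frac{5(2g)^{-1/2}}{1-\theta}+1 .
\]
By Duhamel's formula and Cauchy--Schwarz, $|\bu(t)|\le1+3\|\bp\|\le C_1$ for $t\le T$, where $C_1$ depends on $g$ and $\alpha'$ but not on $T$. By scale invariance, all solutions therefore satisfy
\[
|u(t)|\le C_1e^{-\alpha't}|u(0)|,\qquad0\le t\le T .
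\]
Choose $T$ with $C_1\le e^{(\alpha'-\alpha)T}$. Since the bound holds for all initial conditions on one event, we can apply it on consecutive intervals of length $T$. This proves the theorem with $C=C_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The first claim is a special case of Theorem~\ref{thm:main}. If $g>1$, the linearization $gX-1$ has an eigenvalue with positive real part with high probability, by the circular law \cite{TV}. By the centre-stable manifold theorem \cite[Theorem III.7]{Shub}, applied to the time one map, every orbit converging to zero eventually lies in a fixed $C^1$ submanifold of positive codimension. The time one map is a diffeomorphism, so the countably many preimages of this submanifold are null sets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radius}]
Let $|u_0|\le1$ and $u_{t+1}=X\Phi_{t+1}(u_t)$, so that $|u_t|\le3^t$. Put $\theta=k/(k+1)$. On $\cH=\R^{\{0,\dots,k\}}$ define $(\cK f)_0=0$ and $(\cK f)_{t+1}=\theta f_t$. Let $\bu$ have columns $\theta^tu_t$, let $\bp$ have columns $\theta^t\Phi_{t+1}(u_t)$ for $t<k$ and last column zero, and let $\br=(u_0,0,\dots,0)$. Then $\bu=\br+X\cK\bp$, $\|\bp\|\le\|\bu\|$ and $\|\br\|_*\le1$. We build $\mathfrak G$ as before, now from $k$-tuples of net points. Proposition~\ref{prop:key} gives $\|\bu\|\le\theta\|\bu\|+5(k+1)+1$. Hence
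\[
|u_k|\le\theta^{-k}\|\bu\|\le6e(k+1)^2\le17(k+1)^2 .
\]
Taking $k$ large gives the upper bound on $\rho_{\mathfrak L}(X)$. The lower bound follows from $\rho_{\mathfrak L}(X)\ge\rho(X)$ and the circular law.
\end{proof}

\section{Step 1. Ginibre ensemble: all solutions are nearly Gaussian}\label{sec:step1}

In this section $k\le n'\le n$, the matrix $W$ has size $n'\times n'$, and $H,H',x,y,r,z$ have size $n'\times k$.

\begin{proposition}\label{prop:gauss}
Fix $k\in\N$, $\theta<1$ and $R,\epsilon>0$. There are $\epsilon_0,c>0$ such that the following holds for large $n$, uniformly in all other data. Let $\Psi:\R^{n'\times k}\to\R^{n'\times k}$ be $\theta$-Lipschitz, let $0\le a\le R$, and let $\cZ$ be a nonempty subset of the ball of radius $R$. Let $D$ be a positive semidefinite $k\times k$ matrix with $\|D\|\le R$, and let $\cB$ be a Borel set with $\P(HD\in\cB)\ge1/2$. Then, with probability at least $1-e^{-cn}$, every pair $(x,y)$ with $\|Wx-y\|\le\epsilon_0$ and
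\begin{equation}\label{cond}
\begin{gathered}
\|x\|,\|y\|\le R,\qquad\|(x^Tx)^{1/2}-D\|\le\epsilon_0,\\
\|x-\Psi(y+r)-z\|\le\epsilon_0\quad\text{for some }\|r\|_*\le a,\ z\in\cZ,
\end{gathered}
\end{equation}
satisfies
\begin{equation}\label{close}
\inf_{G\in\cB}\|y-G\|_*<s_0:=\frac{\theta a+w(\cZ)}{1-\theta}+\epsilon .
\end{equation}
\end{proposition}

\begin{proof}
In this proof $C$ depends only on $k$ and $R$. Let $\cA$ be the deterministic set of pairs that satisfy \eqref{cond} and violate \eqref{close}. We may assume that it is nonempty. Define
\[
\mathsf P:=\inf_{(x,y)\in\cA}\|Wx-y\|_*,\qquad
\mathsf A:=\inf_{(x,y)\in\cA}\Big[\|HD-y\|_*+\langle H',x\rangle\Big].
\]
Both are $Cn^{-1/2}$-Lipschitz functions of standard Gaussian vectors.

Take an $\epsilon_0$-net of $\cA$; it has $e^{O(n)}$ points. For each of them write $x=O(x^Tx)^{1/2}$ with $O^TO=1$, and replace $x$ by $OD$. This moves $x$ by at most $\epsilon_0$. The two operations change $\E\mathsf P$ and $\E\mathsf A$ by at most $C\epsilon_0$. Theorem~\ref{thm:gordon} with $Q=D^2$, $P=1$, $\cU=\{U:U^TU=1\}$ and $f=-\langle U,y\rangle$ now gives
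\begin{equation}\label{PA}
\E\mathsf P\ge\E\mathsf A-C\epsilon_0-o(1).
\end{equation}

With probability at least $1/3$ the matrix $G=HD$ lies in $\cB$ and satisfies $\|G\|\le2R$. Fix such a $G$. Every pair in $\cA$ then has $s_0\le\|y-G\|_*\le3\sqrt kR$. If $\|y-G\|_*\le s$, then $x$ is within $\epsilon_0$ of a matrix $\Psi(G+V)+z$ with $\|V\|_*\le s+a$ and $z\in\cZ$. By \eqref{SF} and the symmetry of $H'$,
\[
\E_{H'}\sup\big\{-\langle H',x\rangle:(x,y)\in\cA,\ \|y-G\|_*\le s\big\}\le\theta(s+a)+w(\cZ)+C\epsilon_0
\]
for $s\le3\sqrt kR+1$, whenever the set is nonempty. By Gaussian concentration, with high probability the suprema obey the same bound, with a larger $C$, for all the finitely many $s\in\epsilon_0\N$ in this range. Rounding $\|y-G\|_*$ up to such an $s$, we find that with probability at least $1/4$
\[
\mathsf A\ge(1-\theta)s_0-\theta a-w(\cZ)-C\epsilon_0=(1-\theta)\epsilon-C\epsilon_0 .
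\]
By concentration the same lower bound holds for $\E\mathsf A$, up to $o(1)$. For $\epsilon_0$ small, \eqref{PA} and concentration give $\mathsf P\ge(1-\theta)\epsilon/2>\sqrt k\,\epsilon_0$ with probability at least $1-e^{-cn}$. On this event no pair in $\cA$ has $\|Wx-y\|\le\epsilon_0$.
\end{proof}

\section{Step 2. i.i.d.\ ensemble: bounded entries and finitely many columns}\label{sec:step2}

Set $m:=\lceil n/\log n\rceil$.

\begin{proposition}\label{prop:bounded}
Let $X$ satisfy Assumption~\ref{ass} with $\chi$ bounded. Fix $k\in\N$, $\theta<1$ and $R,\epsilon>0$. There is $c>0$ such that the following holds for large $n$, uniformly in all other data. Let $\Psi:\R^{n\times k}\to\R^{n\times k}$ be $\theta$-Lipschitz, let $0\le a\le R$, and let $\cZ$ be a nonempty subset of the ball of radius $R$. With probability at least $1-e^{-cn}$, whenever
\[
x=\Psi(Xx+r)+z,\qquad\|x\|\le R,\quad\|r\|_*\le a,\quad z\in\cZ,
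\]
and $B\in\R^{k\times k}$ has $\|B\|_{\op}\le1$, we have
\begin{equation}\label{bounded}
\|XxB\|\le\|xB\|+\frac{4(a+w(\cZ))}{1-\theta}+\max_{|S|=m}\|X_Sz\|+\epsilon .
\end{equation}
\end{proposition}

We separate the large rows of $x$ and $Xx$ from the others, in the spirit of the decomposition into compressible and incompressible vectors \cite{RV}. For a set $S$ of $m$ indices put $I=S^c$. Let $\cA_S$ be the set of pairs $(x,y)$ such that
\begin{equation}\label{AS1}
\|x\|\le R,\qquad\|y\|\le3R,\qquad y_S=X_Sx,\qquad|x_i|,|y_i|\le\frac{\log n}{\sqrt n}\quad(i\in I),
\end{equation}
and such that, for some $r,z,B$ as in the proposition,
\begin{equation}\label{AS2}
x=\Psi(y+r)+z,\qquad\|yB\|>\|xB\|+\frac{4(a+w(\cZ))}{1-\theta}+\|X_Sz\|+\epsilon .
\end{equation}
This set depends on $X$ only through the rows $X_S$. Let $X^{(S)}$ be the matrix obtained from $X$ by replacing the block $X_{II}$ with an independent Gaussian block $W$.

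\begin{lemma}\label{lem:lindeberg}
For every fixed $\epsilon_1>0$, uniformly in $S$,
\[
\P\big(\exists(x,y)\in\cA_S:Xx=y\big)\le e^{o(n)}\Big[\P\big(\exists(x,y)\in\cA_S:\|X^{(S)}x-y\|\le\epsilon_1\big)+e^{-n}\Big].
\]
\end{lemma}

\begin{lemma}\label{lem:hybrid}
There are $\epsilon_1,c>0$ such that, uniformly in $S$,
\[
\P\big(\exists(x,y)\in\cA_S:\|X^{(S)}x-y\|\le\epsilon_1\big)\le e^{-cn}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:bounded}]
Suppose that $\|X\|_{\op}\le3$ and that \eqref{bounded} fails for some solution $x$. At most $10R^2n/\log^2n\le m$ rows of $x$ or $Xx$ have norm above $n^{-1/2}\log n$. Hence $(x,Xx)\in\cA_S$ for some $S$. There are $\binom nm=e^{o(n)}$ sets $S$, so the two lemmas and Lemma~\ref{lem:norm}(i) finish the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lindeberg}]
We apply Lindeberg's method to a smoothed minimum, as in \cite{Cha,OT}, but on the exponential scale. Condition on $X_S$, so that $\cA_S$ is fixed, and assume that it is nonempty. Let $\mathcal N\subset\cA_S$ be an $n^{-2}$-net with $\log|\mathcal N|\le Cn\log n$. Fix a smooth $\psi:\R^k\to[0,1]$ with $\psi(v)=0$ for $|v|\le\epsilon_1/4$ and $\psi(v)=1$ for $|v|\ge\epsilon_1/2$. Define
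\[
J(x,y):=\sum_{i\in I}\psi\big(\sqrt n\,(Xx-y)_i\big),\qquad
Y(X):=\Big(\sum_{(x,y)\in\mathcal N}e^{-(\log n)^5J(x,y)}\Big)^{1/\log^2n}.
\]
If $Xx=y$ for a pair in $\cA_S$, then $J$ vanishes at a nearby point of $\mathcal N$, because $\|X\|_{\op}\le C\sqrt n$ always. In that case $Y(X)\ge1$. So the conditional probability to be estimated is at most $\E Y(X)$.

Let $i,j\in I$. For $\ell\le3$ the $\ell$-th derivative of $J$ in $\chi_{ij}$ is bounded by $C|x_j|^\ell$. By \eqref{AS1}, for arbitrary values of all entries,
\[
\Big|\frac{\partial^\ell Y}{\partial\chi_{ij}^\ell}\Big|\le C\Big(\frac{\log^6n}{\sqrt n}\Big)^\ell Y,\qquad\ell=1,2,3 .
\]
In particular, as a function of $s=\chi_{ij}$ alone, $e^{-|s|}Y(0)\le Y(s)\le e^{|s|}Y(0)$. Expand to second order at $s=0$. Since the first two moments agree, replacing $\chi_{ij}$ by a standard Gaussian changes $\E Y$ by a factor $1+O(n^{-3/2}\log^{18}n)$. After at most $n^2$ replacements we get $\E Y(X)\le e^{o(n)}\E Y(X^{(S)})$.

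From now on $J$ is computed with $X^{(S)}$. Since $Y\le e^{o(n)}\exp(-(\log n)^3\min_{\mathcal N}J)$,
\[
\E Y(X^{(S)})\le e^{o(n)}\Big[\P\big(\min_{\mathcal N}J\le n/\log^3n\big)+e^{-n}\Big].
\]
If $\min_{\mathcal N}J\le n/\log^3n$, then for some $T\subset I$ with $|T|\le n/\log^3n$ the following event $\Omega_T$ occurs: there is $(x,y)\in\mathcal N$ with $|(X^{(S)}x-y)_i|\le\epsilon_1/(2\sqrt n)$ for all $i\notin T$. There are $e^{o(n)}$ sets $T$.

Fix $T$. The event $\Omega_T$ is determined by the rows outside $T$, and so is the first pair $(x,y)\in\mathcal N$ that witnesses it. For this pair $\|y_T\|^2\le1/\log n$ by \eqref{AS1}, and the conditional expectation of $\|(X^{(S)}x)_T\|^2$ is at most $R^2/\log^3n$. So with conditional probability at least $1/2$ it satisfies $\|X^{(S)}x-y\|\le\epsilon_1$. Therefore
\[
\P(\Omega_T)\le2\P\big(\exists(x,y)\in\cA_S:\|X^{(S)}x-y\|\le\epsilon_1\big).
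\]
Sum over $T$ and average over $X_S$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hybrid}]
In this proof $C$ depends only on $k,\theta,R,\epsilon$, and not on $\epsilon_1$. We may assume $\|X_S\|_{\op},\|X_{IS}\|_{\op}\le3$. Given $(x,y)\in\cA_S$ and the corresponding $r$, choose $\xi,\zeta\in\R^{S\times k}$ and a positive semidefinite $D$ from fixed $\epsilon_1$-nets of bounded sets, so that
\begin{equation}\label{nets}
\|x_S-\xi\|\le\epsilon_1,\qquad\|(y+r)_S-\zeta\|\le\epsilon_1,\qquad\|(x_I^Tx_I)^{1/2}-D\|\le\epsilon_1,
\end{equation}
and $\|\xi\|,\|D\|\le R$. As $m=o(n)$, there are $e^{o(n)}$ triples $(\xi,\zeta,D)$. It suffices to treat one of them.

For $G\in\R^{I\times k}$ let $\widetilde G:=G+X_{IS}\xi$. Let $\Gamma(G)\in\R^{n\times k}$ be the value of $\Psi$ at the matrix whose rows in $S$ form $\zeta$ and whose rows in $I$ form $\widetilde G$. The map $\Gamma$ is $\theta$-Lipschitz and \emph{independent of $X_S$}. Define
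\[
\cB:=\Big\{G:\ \|\widetilde G^T\widetilde G-D^2-\xi^T\xi\|\le\epsilon_1,\quad\|X_S\Gamma(G)\|\le\epsilon_1\|\Gamma(G)\|\Big\}.
\]
For $G=HD$, the $n-m$ rows of $\sqrt n\,\widetilde G$ are i.i.d., centred and uniformly subgaussian, with covariance $D^2+\xi^T\xi$. Given $\Gamma=\Gamma(HD)\neq0$, the quantity $n\|X_S\Gamma\|^2/\|\Gamma\|^2$ is a sum of $m=o(n)$ independent, uniformly subexponential variables of mean one. Bernstein's inequality shows that $HD\in\cB$ with probability at least $1-e^{-cn}$. By Markov's inequality, $\P_H(HD\in\cB)\ge1/2$ for all $(X_S,X_{IS})$ outside an event of probability $2e^{-cn}$. We condition on such $(X_S,X_{IS})$.

Apply Proposition~\ref{prop:gauss} to $W$, the map $G\mapsto\Gamma(G)_I$ and the set $\{z_I:z\in\cZ\}$, whose width is at most $w(\cZ)$. We use radius $6R$ and accuracy $\epsilon/5$, and we take $\epsilon_1\le\epsilon_0/4$. We claim that on the resulting event no pair $(x,y)\in\cA_S$ satisfies both \eqref{nets} and $\|X^{(S)}x-y\|\le\epsilon_1$.

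Suppose that $(x,y)$ is such a pair and put $y':=y_I-X_{IS}\xi$. Then
\[
\|Wx_I-y'\|\le4\epsilon_1,\qquad\|x-\Gamma(y'+r_I)-z\|\le\epsilon_1,\qquad\|r_I\|_*\le a .
\]
So the proposition applies to $(x_I,y')$ and yields $G\in\cB$ with
\[
\|y'-G\|\le s_1:=\frac{\theta a+w(\cZ)}{1-\theta}+\frac\epsilon5 .
\]
We have $y_I-\widetilde G=y'-G$. Also $\|\widetilde G^T\widetilde G-x^Tx\|\le C\epsilon_1$ by \eqref{nets} and the first condition in $\cB$. Hence
\[
\|y_IB\|\le\|\widetilde GB\|+s_1\le\|xB\|+s_1+C\sqrt{\epsilon_1}.
\]
Next, $\|x-z-\Gamma(G)\|\le s_1+a+\epsilon_1$, and in particular $\|\Gamma(G)\|\le C$. The second condition in $\cB$ gives
\[
\|y_S\|=\|X_Sx\|\le\|X_Sz\|+3(s_1+a)+C\epsilon_1 .
\]
Add the last two bounds and use $s_1+a=(a+w(\cZ))/(1-\theta)+\epsilon/5$. For $\epsilon_1$ small the result contradicts \eqref{AS2}.
\end{proof}

\section{Step 3. i.i.d.\ ensemble: four moments and continuous time}\label{sec:step3}

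\begin{proof}[Proof of Proposition~\ref{prop:key}]
In this proof $C$ depends only on $R,\lambda,\theta$ and $\|\cK\|_{\HS}$. Let $\epsilon'>0$ be small. Since $\cK$ is compact, there is a subspace $\cH_0\supset\cE$ of finite dimension $k$ whose orthogonal projection $\Pi$ satisfies $\|(1-\Pi)\cK\|_{\op}\le\epsilon'$. We identify $\cH_0^n$ with $\R^{n\times k}$. Take $\widehat X$ from Lemma~\ref{lem:norm}(ii) with accuracy $\epsilon'$, and work on the events of that lemma, including $\|\widehat X\|_{\op}\le3$. For $F\in\mathfrak G$, the restriction $\Psi$ of $\Pi\cK F$ to $\cH_0^n$ is $\theta$-Lipschitz.

Assume \eqref{loop} and define the following elements of $\cH_0^n$:
\[
x^0:=\Pi\cK\bp,\qquad u^0:=\br+\widehat Xx^0,\qquad z:=\Pi\cK\bz,\qquad x:=\Psi(u^0)+z .
\]
Then $\|x^0-\cK\bp\|+\|u^0-\bu\|\le C\epsilon'$. Since $x-x^0=\Pi\cK(F(u^0)+\bz-\bp)$,
\[
\|x-x^0\|_*\le\|\cK\|_{\HS}\|F(u^0)+\bz-\bp\|\le C\epsilon' .
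\]
Note that this constant does not depend on $k$. With $r:=\br+\widehat X(x^0-x)$ we obtain the exact relations
\[
u^0=\widehat Xx+r,\qquad x=\Psi(\widehat Xx+r)+z,\qquad\|r\|_*\le\|\br\|_*+C\epsilon' .
\]

Let $\cZ_t$ be the set of all $\Pi\cK\bz$ with $\|\bz\|\le t$ and at most $\delta n$ nonzero rows in $\bz$. The rows $H_i\in\cH_0$ of $H$ satisfy $\E|\cK^*H_i|^4\le3n^{-2}\|\cK\|_{\HS}^4$. By the Cauchy--Schwarz and Jensen inequalities,
\[
w(\cZ_t)\le t\,\E\max_{|T|\le\delta n}\Big(\sum_{i\in T}|\cK^*H_i|^2\Big)^{1/2}
\le t\Big(\delta n\sum_{i=1}^n\E|\cK^*H_i|^4\Big)^{1/4}\le t(3\delta)^{1/4}\|\cK\|_{\HS}.
\]
Moreover $\|\widehat X_Sz\|\le(\omega(\delta)+\epsilon')\|\bz\|$ for $|S|=m$, by Lemma~\ref{lem:norm}(iii).

We apply Proposition~\ref{prop:bounded} to $\widehat X$, with radius $R+1$ and accuracy $\epsilon'$. By a union bound its conclusion holds with high probability for all $F\in\mathfrak G$, all $a\in\epsilon'\N\cap[0,R+1]$ and all sets $\cZ_t$ with $t\in\epsilon'\N\cap[0,R+1]$. We round $\|r\|_*$ and $\|\bz\|$ up to such $a$ and $t$. For $f\in\cH_0$ we have $|Bf|=|(\Pi B^*B\Pi)^{1/2}f|$, so $B$ may be replaced by a $k\times k$ matrix of operator norm at most one. This gives
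\[
\|B\widehat Xx\|\le\|B\cK\bp\|+\frac{4\|\br\|_*+4(3\delta)^{1/4}\|\cK\|_{\HS}\|\bz\|}{1-\theta}+\omega(\delta)\|\bz\|+C\epsilon' .
\]
Finally $\|B\bu\|\le\|B\widehat Xx\|+\|\br\|_*+C\epsilon'$. For $\epsilon'$ small this proves \eqref{key}.
\end{proof}

\section{Symmetry of overlaps and the min--max inequality}\label{sec:gordon}

Let $(x_\sigma)_{\sigma\in\Sigma}$ be as in Theorem~\ref{thm:gordon}, and let $x_\sigma^1,\dots,x_\sigma^k$ be the columns of $x_\sigma$. For $p<q$ put
\[
A^{pq}(\sigma,\sigma'):=\langle x_\sigma^p,x_{\sigma'}^q\rangle-\langle x_\sigma^q,x_{\sigma'}^p\rangle .
\]
These are the entries of $x_\sigma^Tx_{\sigma'}-x_{\sigma'}^Tx_\sigma$ above the diagonal. List the kernels $A^{pq}$ and $(A^{pq})^2$ as $K^1,\dots,K^d$. Each of them has the form
\[
K^j(\sigma,\sigma')=\langle\psi_j(\sigma),\varphi_j(\sigma')\rangle,\qquad|\psi_j|,|\varphi_j|\le C,\qquad K^j(\sigma,\sigma)=0 .
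\]
For $A^{pq}$ take $\psi(\sigma)=(x^p_\sigma,-x^q_\sigma)$ and $\varphi(\sigma)=(x^q_\sigma,x^p_\sigma)$. For its square take $\psi\otimes\psi$ and $\varphi\otimes\varphi$. With independent standard Gaussian vectors $\mathbf g_j$ and a parameter $\eta\in\R^d$, define the perturbation
\begin{equation}\label{pert}
h_\eta(\sigma):=\sum_{j=1}^d\big\langle\mathbf g_j,\ s\varphi_j(\sigma)+\eta_j\psi_j(\sigma)\big\rangle,\qquad s:=n^{2/5}.
\end{equation}
We write $\E_\eta$ for the average over $\eta\in[-b,b]^d$, where $b:=n^{3/10}$. The symbol $\E$ refers only to the Gaussian variables.

\begin{lemma}\label{lem:sym}
Let $\Lambda(\sigma)$, $\sigma\in\Sigma$, be $C_0\sqrt n$-Lipschitz functions of one standard Gaussian vector, independent of the $\mathbf g_j$. Let $\langle\cdot\rangle_\eta$ denote the average over independent samples $\sigma^1,\sigma^2,\dots$ from the probability measure on $\Sigma$ proportional to $e^{\Lambda(\sigma)+h_\eta(\sigma)}$. Then, for all $p<q$,
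\[
\E_\eta\E\big\langle|A^{pq}(\sigma^1,\sigma^2)|\big\rangle_\eta\le Cn^{-1/80},\qquad C=C(k,L,C_0).
\]
\end{lemma}

\begin{proof}
We first derive Ghirlanda--Guerra identities for the kernels $K^j$ by the usual convexity argument, see \cite[Chapter 3]{Pan13}. The form of \eqref{pert}, with $b\ll s$, allows kernels that are not symmetric.

Fix $j$ and write $K_{\ell\ell'}=K^j(\sigma^\ell,\sigma^{\ell'})$ and $\xi(\sigma)=\langle\mathbf g_j,\psi_j(\sigma)\rangle$. For $|\eta_j|\le2b$ we have $\E\,\xi(\sigma)h_\eta(\sigma')=sK^j(\sigma,\sigma')+O(b)$. Let $F=F(\sigma^1,\sigma^2)$ be deterministic with $|F|\le C$. Gaussian integration by parts and $K_{11}=0$ give
\begin{equation}\label{ibp}
\E\langle\xi(\sigma^1)\rangle_\eta=-s\,\E\langle K_{12}\rangle_\eta+O(b),\qquad
\E\langle F\xi(\sigma^1)\rangle_\eta=s\,\E\langle F(K_{12}-2K_{13})\rangle_\eta+O(b).
\end{equation}

Consider $\Xi:=\log\sum_\sigma e^{\Lambda(\sigma)+h_\eta(\sigma)}$ and $\overline\Xi:=\E\Xi$ as functions of $\eta_j$. They are convex, $\Xi'=\langle\xi\rangle_\eta$, and $\Xi''=\langle(\xi-\langle\xi\rangle_\eta)^2\rangle_\eta$. On $[-2b,2b]$ we have $|\overline\Xi'|\le Cs$ by \eqref{ibp}, and $\E|\Xi-\overline\Xi|\le C\sqrt n$ by Gaussian concentration. Integrating $\overline\Xi''$ gives
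\[
\E_\eta\E\big\langle(\xi-\langle\xi\rangle_\eta)^2\big\rangle_\eta\le Cs/b .
\]
Comparing the derivatives of the two convex functions with difference quotients of step $v=n^{1/5}$ gives
\[
\E|\Xi'(\eta_j)-\overline\Xi'(\eta_j)|\le\overline\Xi'(\eta_j+v)-\overline\Xi'(\eta_j-v)+C\sqrt n/v .
\]
The average of the right side over $\eta_j\in[-b,b]$ is at most $Csv/b+C\sqrt n/v\le Cb$. Together these bounds show that $\E_\eta\E\langle|\xi-\E\langle\xi\rangle_\eta|\rangle_\eta\le Cb$. So we may replace $\xi(\sigma^1)$ by its mean in the second formula of \eqref{ibp}. After division by $s$ we obtain
\begin{equation}\label{GG}
\Big|2\E\langle FK_{13}\rangle_\eta-\E\langle FK_{12}\rangle_\eta-\E\langle F\rangle_\eta\,\E\langle K_{12}\rangle_\eta\Big|\le\varepsilon(\eta),
\qquad\E_\eta\,\varepsilon(\eta)\le Cn^{-1/10}.
\end{equation}

Now write $A_{\ell\ell'}=A^{pq}(\sigma^\ell,\sigma^{\ell'})=-A_{\ell'\ell}$ and $\Theta:=A_{12}+A_{23}+A_{31}$. Antisymmetry gives $\langle A_{12}\rangle_\eta=0$. By exchangeability and \eqref{GG} for the kernel $A^{pq}$, with $F=A_{12}$,
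\begin{equation}\label{cocycle}
\E\langle\Theta^2\rangle_\eta=3\E\langle A_{12}^2\rangle_\eta-6\E\langle A_{12}A_{13}\rangle_\eta\le3\varepsilon(\eta).
\end{equation}
Heron's identity states that for real numbers $a_1,a_2,a_3$ with sum $\Theta$,
\[
2(a_1^2a_2^2+a_2^2a_3^2+a_3^2a_1^2)-(a_1^4+a_2^4+a_3^4)=\Theta(\Theta-2a_1)(\Theta-2a_2)(\Theta-2a_3).
\]
Apply it to the bounded variables $A_{12},A_{23},A_{31}$, take averages and use \eqref{cocycle}:
\[
2\E\langle A_{12}^2A_{13}^2\rangle_\eta-\E\langle A_{12}^4\rangle_\eta\le C\sqrt{\varepsilon(\eta)} .
\]
By \eqref{GG} for the kernel $(A^{pq})^2$, with $F=A_{12}^2$, the left side is at least $(\E\langle A_{12}^2\rangle_\eta)^2-\varepsilon(\eta)$. Therefore $\E_\eta(\E\langle A_{12}^2\rangle_\eta)^2\le Cn^{-1/20}$, and Jensen's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gordon}]
Our error bound will not depend on $\cU$ or $f$, so by approximation we may assume that $\cU$ is finite. Let $\gamma$ be an independent centred Gaussian variable with variance $\langle P,Q\rangle/n$. For $t\in[0,1]$ set
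\[
Y_t(\sigma,U):=\sqrt t\,\Big[\langle U,Wx_\sigma\rangle+\gamma\Big]+\sqrt{1-t}\,\Big[\langle U,HQ^{1/2}\rangle+\langle H'P^{1/2},x_\sigma\rangle\Big]+f(\sigma,U).
\]
Write $x=x_\sigma$ and $x'=x_{\sigma'}$. Between $(\sigma,U)$ and $(\sigma',U')$, the covariances of the two brackets are
\[
\frac1n\big(\langle U^TU',x^Tx'\rangle+\langle P,Q\rangle\big)\qquad\text{and}\qquad\frac1n\big(\langle U^TU',Q\rangle+\langle P,x^Tx'\rangle\big).
\]
Their difference is $\Delta/n$, where
\[
\Delta:=\big\langle P-U^TU',\ Q-x^Tx'\big\rangle .
\]
If $\sigma=\sigma'$, then $\Delta=0$ for all $U,U'$. In general, the symmetric parts of the two factors are $\frac12(U-U')^T(U-U')$ and $\frac12(x-x')^T(x-x')$. Both are positive semidefinite, so their inner product is nonnegative. What remains is the inner product of the antisymmetric parts, and hence
\begin{equation}\label{Delta}
\Delta\ge-C\sum_{p<q}|A^{pq}(\sigma,\sigma')| .
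\end{equation}

Fix $\beta\ge1$, put $\beta':=n(1+\log|\cU|)$, and define
\[
M_t(\sigma):=\frac1{\beta'}\log\sum_{U\in\cU}e^{\beta'Y_t(\sigma,U)},\qquad
\mathsf F_t:=-\frac1{\beta n}\log\sum_{\sigma\in\Sigma}e^{-\beta nM_t(\sigma)+h_\eta(\sigma)} .
\]
The variables $h_\eta(\sigma)$ are centred Gaussians of variance at most $Cs^2$. By Jensen's inequality, used in both directions, removing $h_\eta$ changes $\E\mathsf F_t$ by at most $Cs^2/n=Cn^{-1/5}$. Thus
\begin{equation}\label{soft}
\Big|\E_\eta\E\mathsf F_t-\E\min_\sigma\max_UY_t(\sigma,U)\Big|\le\frac L\beta+Cn^{-1/5}.
\end{equation}

Let $\pi(\sigma,U):=\partial\mathsf F_t/\partial Y_t(\sigma,U)$. This is a probability measure on $\Sigma\times\cU$, and its marginal on $\Sigma$ is the measure of Lemma~\ref{lem:sym} with $\Lambda=-\beta nM_t$. For $\sigma\ne\sigma'$,
\[
\frac{\partial^2\mathsf F_t}{\partial Y_t(\sigma,U)\,\partial Y_t(\sigma',U')}=\beta n\,\pi(\sigma,U)\pi(\sigma',U').
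\]
The terms with $\sigma=\sigma'$ do not contribute to the Gaussian interpolation formula, since $\Delta$ vanishes there. By \eqref{Delta}, for $0<t<1$,
\[
\frac{\dd}{\dd t}\E\mathsf F_t=\frac\beta2\,\E\sum_{\sigma,U,\sigma',U'}\pi(\sigma,U)\pi(\sigma',U')\,\Delta
\ge-C\beta\sum_{p<q}\E\big\langle|A^{pq}(\sigma^1,\sigma^2)|\big\rangle_\eta .
\]
Each $Y_t(\sigma,U)$ has variance at most $2L^2/n$, so $\Lambda(\sigma)$ is $2L\beta\sqrt n$-Lipschitz in the underlying standard Gaussian variables. Lemma~\ref{lem:sym} therefore applies uniformly in $t$, and
\[
\E_\eta\E\mathsf F_1\ge\E_\eta\E\mathsf F_0-C(k,L,\beta)\,n^{-1/80}.
\]
The variable $\gamma$ is centred and does not depend on $(\sigma,U)$. So \eqref{soft} yields \eqref{gordon} with error $2L/\beta+C(k,L,\beta)n^{-1/80}$. The infimum of this quantity over $\beta\ge1$ tends to zero as $n\to\infty$.
\end{proof}

\appendix

\section{Proof of Theorem~\ref{thm:echo}}\label{app:echo}

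We treat continuous time and indicate the changes for discrete time at the end. Increase $R_0$ so that $R_0>3\sup|\phi|+b_0$. On the event $\|X\|_{\op}\le3$, the ball $\{|u|\le R_0\sqrt n\}$ is then forward invariant, and every solution enters it in finite time. Fix $\alpha'\in(\alpha,1-g)$.

We claim that there is a constant $C_2$ such that for every $T>0$ there is $T_0>0$ with the following property. With high probability, any two solutions on $[-T_0,T]$ that have the same admissible input and stay in the ball satisfy
\begin{equation}\label{claim}
|u(T)-u'(T)|\le C_2e^{-\alpha'T}|u(0)-u'(0)| .
\end{equation}
Given the claim, choose $T$ with $C_2\le e^{(\alpha'-\alpha)T}$. The class of admissible inputs is invariant under time shifts, so \eqref{claim} can be iterated from time $T_0$ on. Over any time span $t$ the difference of two solutions grows by at most a factor $e^{4t}$. This proves the exponential bound. For a constant input, the map $u\mapsto gX\phi(u)+b$ has a fixed point in the ball by Brouwer's theorem, and the bound shows that it attracts every solution.

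To prove the claim we apply Proposition~\ref{prop:key} to the two solutions and their normalized difference at once. Let $L\ge1$ be a Lipschitz constant of $\phi'$, and let $M$ be large, to be chosen after $T$. Define $\theta,\lambda,\vartheta,T_0$ by
\[
\theta^2=\frac g{1-\alpha'},\qquad\lambda=\frac1\theta,\qquad\vartheta=\frac{\lambda-1}{LM},\qquad2R_0e^{-\alpha'T_0}=\vartheta .
\]
Let $\cH=L^2[-T_0,T]\oplus L^2[-T_0,T]\oplus L^2[0,T]$, and let $B$ be the projection onto the third summand. Let $\cK$ act on each summand as in \eqref{K}, with the integral starting at the left endpoint. Then $\|\cK\|_{\op}\le\theta^2$ and $\|\cK\|_{\HS}^2\le2(T+T_0)$.

We may assume $u(0)\ne u'(0)$. Put $v:=(u-u')/|u(0)-u'(0)|$ on $[0,T]$. With products taken coordinatewise,
\[
\dot v=-v+gX\big(d(u,u')v\big),\qquad d(s,s'):=\int_0^1\phi'\big(\tau s+(1-\tau)s'\big)\,\dd\tau .
\]
Here $|d|\le1$ and $d$ is $L$-Lipschitz. Since $|\dot v|\le4|v|$, we have $\sum_i\sup_{t\le T}v_i(t)^2\le2+2T\int_0^T|\dot v|^2\le C_T$. So at most $\delta n$ coordinates of $v$ ever exceed $M/\sqrt n$ in modulus, where $\delta:=C_T/M^2$.

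Let $q(t):=\int_{-T_0}^te^{-(t-s)}b(s)\,\dd s$ and set
\[
\bu:=e^{\alpha't}\Big(\frac{u-q}{\sqrt n},\ \frac{u'-q}{\sqrt n},\ \vartheta v\Big),\qquad
\bp:=e^{\alpha't}\Big(\frac{\phi(u)}{\sqrt n},\ \frac{\phi(u')}{\sqrt n},\ \vartheta\,d(u,u')v\Big).
\]
By Duhamel's formula $\bu=\br+X\cK\bp$, where $\br$ is a sum of three rank one terms with fixed exponential time profiles. The choice of $T_0$ gives
\[
\|\br\|_*\le(2g)^{-1/2}\big(2R_0e^{-\alpha'T_0}+\vartheta\big)=2(2g)^{-1/2}\vartheta .
\]

For $\mathbf f=(f^1,f^2,f^3)\in\cH^n$ put $s^j:=\sqrt n\,e^{-\alpha't}f^j+q$ for $j=1,2$, and define
\[
F_q(\mathbf f):=\Big(\frac{e^{\alpha't}\phi(s^1)}{\sqrt n},\ \frac{e^{\alpha't}\phi(s^2)}{\sqrt n},\ d(s^1,s^2)\,[f^3]\Big),
\]
where $[\,\cdot\,]$ projects each coordinate onto the centred interval of radius $\vartheta Me^{\alpha't}/\sqrt n$. The map $F_q$ is Lipschitz with constant $1+L\vartheta M=\lambda$. The difference $\bz:=\bp-F_q(\bu)$ comes only from this truncation. It has at most $\delta n$ nonzero rows, and $\|\bz\|\le\|B\bu\|$.

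The curves $q/\sqrt n$ are uniformly bounded, uniformly Lipschitz and take values in a space of dimension $o(n)$. So for every fixed accuracy they have a net of cardinality $e^{o(n)}$ in the uniform norm. Since $F_q(\mathbf f)$ is Lipschitz in $q/\sqrt n$, uniformly in $\mathbf f$ and $n$, such a net provides the family $\mathfrak G$ required in \eqref{loop}.

For fixed $T$ we have $T_0=O(\log M)$ and $\delta=O(M^{-2})$. We can therefore choose $M$ so large that the coefficient of $\|\bz\|$ in \eqref{key} is at most $(1-\theta)/2$. The operators $B$ and $\cK$ commute and $\|B\bp\|\le\|B\bu\|$. Proposition~\ref{prop:key} with $\epsilon=\vartheta$ now gives
\[
\|B\bu\|\le\theta\|B\bu\|+\frac{10(2g)^{-1/2}\vartheta}{1-\theta}+\frac{1-\theta}2\|B\bu\|+\vartheta .
\]
Hence $\int_0^Te^{2\alpha't}|v(t)|^2\,\dd t=\vartheta^{-2}\|B\bu\|^2$ is bounded by a constant that depends only on $g$ and $\alpha'$. Duhamel's formula for $v$ and Cauchy--Schwarz turn this into \eqref{claim}.

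In discrete time take $\alpha<\alpha'<\log(1/g)$ and $\theta^2=ge^{\alpha'}$, and round $T$ and $T_0$ up to integers. Replace the $L^2$ spaces by sequence spaces and let $\cK$ be $\theta^2$ times the shift. Put $q(t)=b(t-1)$ for $t>-T_0$ and $q(-T_0)=0$. Then $\br$ is supported at the three initial times and $\|\br\|_*\le2\vartheta$. The rest of the proof is unchanged. \qed

\end{document}
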